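\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theo}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{exam}[lemma]{Example}
\newtheorem{exams}[lemma]{Examples}
\newtheorem{rema}[lemma]{Remark}
\newtheorem{formats}[lemma]{Formats}
\newtheorem{density}[lemma]{One-body operators}
\newtheorem{slater}[lemma]{Sums of Slater determinants}
\newtheorem{algo}[lemma]{The algorithm}
\newtheorem{trees}[lemma]{Decomposition trees}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\bo}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
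\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{\textbf{Pure-state $N$-representability\\ via discrete tomography}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the pure-state one-body $N$-representability problem can be solved,
to inverse polynomial accuracy, in deterministic polynomial time when both the
number of fermions and the number of orbitals are part of the input.
The algorithm also constructs a state with the requested density matrix.
The exact problem is shown to lie in $\NP\cap\coNP$.
Both results hold as well for the one-body quantum marginal problem with any
number of particles.
Earlier results of this kind were polynomial in the dimension of the state
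space, which is exponentially large.
Our tool is additivity, a notion from discrete tomography that also appears in Vallejo's approach
to Kronecker coefficients.
All constraints come from additive families of configurations with at most
quadratically many members, and such families can be listed quickly.

\smallskip
AMS subject classification: 81V74, 68Q25, 14L24, 05E10.

{\em Key Words}: $N$-representability, Generalized Pauli constraint, Quantum marginal
problem, Moment polytope, Additivity, Kronecker coefficient.
\end{abstract}

\section{Introduction}

Let $\psi$ be a nonzero vector in $\bigwedge^N\C^d$, that is, a pure state of $N$
fermions in $d$ orbitals.
Its one-body density matrix $\rho(\psi)$ is a Hermitian $d\times d$ matrix, with
eigenvalues $\lambda_1\ge\dots\ge\lambda_d$.
To decide which matrices arise in this way is a classical problem of quantum
chemistry, the pure-state one-body \emph{$N$-representability problem}.
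Coleman~\cite{col} proved in 1963 that for mixed states the only conditions are
\begin{equation}\label{eq:pauli}
0\le\lambda_i\le 1,\qquad \lambda_1+\dots+\lambda_d=N .
\end{equation}
Pure states obey more conditions.
Borland and Dennis~\cite{bode} found those for $N=3$ and $d=6$; one of them is
\begin{equation}\label{eq:bd}
\lambda_1+\lambda_2+\lambda_4\le 2 .
\end{equation}
In general the possible spectra form a convex polytope~\cite{kir,ness}.
Altunbulak and Klyachko~\cite{alkl} described its inequalities, now called
\emph{generalized Pauli constraints}, by means of Schubert calculus.
Klyachko~\cite{kly} did the same for distinguishable particles, where the question
is known as the \emph{one-body quantum marginal problem}.
These descriptions do not give an efficient test, and explicit lists are available
only in small or special cases.

Two general results on the complexity of such problems are known.
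B\"urgisser, Christandl, Mulmuley and Walter~\cite{bcmw} proved that exact
membership in the polytope is in $\NP\cap\coNP$.
B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson~\cite{bfg1,bfg2} gave
randomized algorithms for membership up to an error $\eps$, in time polynomial
in $1/\eps$.
In both results the dimension of the state space counts as part of the input size.
For fermions this dimension is $\binom dN$, while the input consists of $d$ numbers.
So these results are polynomial for a bounded number of particles, and exponential
in general.
The loss cannot be dismissed as an artifact: the corresponding problem for
two-body density matrices is $\mathsf{QMA}$-complete~\cite{lcv}.
As far as we know, the best upper bounds for the pure one-body problem with $N$
unbounded were those valid for the pure two-body problem, namely
$\mathsf{QMA}(2)$~\cite{lcv} and $\mathsf{PSPACE}$~\cite{karu}, and it was open whether
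the one-body problem is tractable.

In this paper we show that it is.
We use a notion that also appears in Vallejo's work on the stability of Kronecker
coefficients~\cite{val}.
A set of cells of a box is \emph{additive}~\cite{flrs} if it is cut out by an
inequality in which each coordinate contributes a weight of its own.
Vallejo used the weights to show that the marginals of an additive set are
extremal, and he stressed that additivity is easy to produce and to check.
We apply the same notion to sets of configurations of particles.
Each constraint on density matrices comes from an additive family with at most
$d^2$ members.
A larger additive family gives no constraint, and any $d^2+1$ of its members supply
a direction in which a trial state can be improved.
Hence one never needs to look at more than polynomially many configurations at a time.

To state the results we treat fermions and distinguishable particles together.
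A \emph{format} is a partition of $[d]=\{1,\dots,d\}$ into nonempty blocks
$I_1,\dots,I_k$, together with integers $0\le N_s\le |I_s|$.
Its state space is
\[
V=\textstyle\bigwedge^{N_1}\C^{I_1}\otimes\dots\otimes\bigwedge^{N_k}\C^{I_k}.
\]
The case $k=1$ describes fermions, and the case $N_1=\dots=N_k=1$ describes $k$
distinguishable particles.
The matrix $\rho(\psi)$ is block diagonal (see Section~\ref{sec:dens}).
A vector in $\R^d$ is \emph{dominant} if it is weakly decreasing along each block.
Let $\lambda(\psi)$ be the dominant vector that lists the eigenvalues of each block of
$\rho(\psi)$, and let
\[
\Delta=\{\lambda(\psi)\mid 0\ne\psi\in V\}.
\]
Vectors carry the Euclidean norm and matrices the Frobenius norm.
We prove the following two theorems.

\begin{theo}\label{th:main}
There is a deterministic algorithm with the following specification.
The input is a format on $d$ orbitals, a dominant rational vector $p\in[0,1]^d$, and a
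number $\eps$ that is the reciprocal of a positive integer.
The output is a nonzero $\psi\in V$, written as a sum of Slater determinants with
entries in $\Q(\sqrt{-1})$, such that
\[
\|\rho(\psi)-\diag(p)\|\le \dist(p,\Delta)+\eps .
\]
The running time is polynomial in $d$, $1/\eps$ and the bit length of $p$.
\end{theo}

\begin{theo}\label{th:exact}
The problem of deciding whether $p\in\Delta$, given a format and a rational vector
$p$ written in binary, is in $\NP\cap\coNP$.
\end{theo}

Three consequences follow; they are derived in Section~\ref{sec:rel}.
The first puts the one-body problem in $\mathsf P$ at inverse polynomial accuracy,
which is the regime in which the two-body problem is $\mathsf{QMA}$-complete.

\begin{coro}\label{co:fermi}
Let $N\le d$, let $\Gamma$ be a Hermitian $d\times d$ matrix over $\Q(\sqrt{-1})$ with
eigenvalues in $[0,1]$, and let $1/\eps$ be a positive integer given in unary.
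One can distinguish in deterministic polynomial time between the case that
$\|\rho(\psi)-\Gamma\|\le\eps$ for some nonzero $\psi\in\bigwedge^N\C^d$, and the case that
$\|\rho(\psi)-\Gamma\|\ge 2\eps$ for all of them.
\end{coro}

\begin{coro}\label{co:qmp}
The one-body quantum marginal problem for any number of distinguishable particles
is in $\mathsf P$ at inverse polynomial accuracy, and its exact version is in
$\NP\cap\coNP$.
The same holds, also for fermions, if the global state is mixed and the list of its
nonzero eigenvalues is prescribed.
\end{coro}

\begin{coro}\label{co:kron}
The following problems are in $\NP\cap\coNP$, with $k$ and $N$ part of the input and
the parts of all partitions written in binary.

{\rm(a)} Given partitions $\mu^1,\dots,\mu^k$ of $n$, decide whether the $k$-fold
Kronecker coefficient ${\sf g}(m\mu^1,\dots,m\mu^k)$ is positive for some $m\ge1$.

{\rm(b)} Given a partition $\mu$ of $nN$, decide whether the Schur function $s_{m\mu}$
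occurs in the plethysm $h_{mn}[e_N]$ for some $m\ge 1$.
\end{coro}

We do not prove that the exact problem is in $\mathsf P$: our running time is polynomial
in $1/\eps$, not in $\log(1/\eps)$.
The exponent that we obtain is also far too large for practical use.

Section~\ref{sec:dens} fixes notation and collects elementary facts on density
matrices.
Section~\ref{sec:tomo} introduces additive families and the inequalities they
produce.
In Section~\ref{sec:geom} we show that these inequalities are complete, and we find
the direction of improvement mentioned above.
Theorem~\ref{th:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{th:exact} in
Section~\ref{sec:exact}.
Section~\ref{sec:rel} derives the corollaries and compares our arguments with
earlier ones.

\section{Density matrices}\label{sec:dens}

Inner products are antilinear in the first argument.
All constants implied by the symbol $O$ are absolute.

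\begin{formats}
Fix a format and let $N=N_1+\dots+N_k$.
A \emph{configuration} is a set $S\subseteq[d]$ with $|S\cap I_s|=N_s$ for all $s$.
Two configurations are \emph{adjacent} if one arises from the other by exchanging one
element.
We identify $V$ with the subspace of $\bigwedge^N\C^d$ that has the orthonormal basis
$e_S=\bigwedge_{i\in S}e_i$, where $S$ runs over the configurations.
For a family $\A$ of configurations, $V_\A$ is the span of the $e_S$ with $S\in\A$, and
$\Pi_\A$ is the orthogonal projection onto $V_\A$.

Let $\g$ be the space of complex $d\times d$ matrices that are block diagonal with
respect to $I_1,\dots,I_k$, and let $\bo\subseteq\g$ consist of the lower triangular ones.
Let $G$ and $B$ be the groups of invertible elements of $\g$ and $\bo$, and let $K$ be
the group of unitary elements of $\g$.
These groups act on $V$.
A \emph{Slater determinant} is a scalar multiple of $ge_S$, with $g\in G$.
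\end{formats}

\begin{density}
A $d\times d$ matrix $X$ acts on $\bigwedge^N\C^d$ as a derivation $\wh X$.
The map $X\mapsto\wh X$ preserves commutators and adjoints, and we write $\bo\psi$ for
$\{\wh X\psi\mid X\in\bo\}$.
For a matrix unit $E_{ij}$, the operator $\wh E_{ij}$ moves a particle from $j$ to $i$:
it sends $e_S$ to $\pm e_{(S\setminus j)\cup i}$ or to zero.
Its operator norm is at most $1$, so $\|\wh X\|_{\rm op}\le d\|X\|$.

Define a matrix $R(\psi,\chi)$ by $R(\psi,\chi)_{ij}=\langle\chi,\wh E_{ji}\psi\rangle$.
Then
\begin{equation}\label{eq:R}
\tr\bigl(XR(\psi,\chi)\bigr)=\langle\chi,\wh X\psi\rangle,\quad
R(\psi,\chi)^*=R(\chi,\psi),\quad
\|R(\psi,\chi)\|\le d\|\psi\|\|\chi\|,
\end{equation}
and $R(\psi,\chi)\in\g$ for $\psi,\chi\in V$.
The \emph{one-body density matrix} of $\psi\neq0$ is $\rho(\psi)=R(\psi,\psi)/\|\psi\|^2$.
Its eigenvalues lie in $[0,1]$, its $s$-th block has trace $N_s$, and
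$\rho(u\psi)=u\rho(\psi)u^*$ for $u\in K$.
Thus the compact set $M=\{\rho(\psi)\mid 0\ne\psi\in V\}$ consists of the $K$-conjugates
of the matrices $\diag(\lambda)$ with $\lambda\in\Delta$.
\end{density}

For a dominant $p\in[0,2]^d$ we put $P=\diag(p)$ and
\[
F(\psi)=\|\rho(\psi)-P\|^2 .
\]
Then $0\le F\le 9d$.
The Hoffman--Wielandt inequality, applied to each block, gives
\begin{equation}\label{eq:hw}
\min F=\dist(p,\Delta)^2 .
\end{equation}
To a unit vector $\psi$ we associate
\begin{equation}\label{eq:Hxi}
H=\rho(\psi)-P,\qquad \xi=\wh H\psi-\langle\psi,\wh H\psi\rangle\psi .
\end{equation}
Note that $\|H\|\le3\sqrt d$, that $\|\xi\|\le d\|H\|$, and that $\xi\perp\psi$.

\begin{lemma}\label{le:taylor}
Let $\psi$ be a unit vector and $\|w\|\le\frac12$.
Then $\|\rho(\psi+w)-\rho(\psi)\|=O(d\|w\|)$ and
\[
F(\psi+w)=F(\psi)+4\re\langle\xi,w\rangle+O(d^2\|w\|^2)=F(\psi)+O(d^2\|w\|).
\]
\end{lemma}
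\begin{proof}
By~\eqref{eq:R} we have $\rho(\psi+w)=\rho(\psi)+L(w)+O(d\|w\|^2)$, where
\[
L(w)=R(\psi,w)+R(w,\psi)-2\re\langle\psi,w\rangle\,\rho(\psi).
\]
For every Hermitian matrix $Y$,
\begin{equation}\label{eq:diff}
\tr(YL(w))=2\re\bigl\langle \wh Y\psi-\langle\psi,\wh Y\psi\rangle\psi,\ w\bigr\rangle .
\end{equation}
Now expand $\|H+L(w)+O(d\|w\|^2)\|^2$ and use~\eqref{eq:diff} with $Y=H$.
\end{proof}

\begin{slater}\label{pa:slater}
The number $\langle ge_S,g'e_{S'}\rangle$ is the $(S,S')$ minor of $g^*g'$.
The number $\langle ge_S,\wh E_{ji}g'e_{S'}\rangle$ is the coefficient of $z$ in the
$(S,S')$ minor of $g^*(I+zE_{ji})g'$.
These formulas go back to L\"owdin~\cite{low}.
Suppose that $\psi$ is given as a sum of Slater determinants over $\Q(\sqrt{-1})$.
Then $\|\psi\|^2$, the matrix $\rho(\psi)$, and any requested coordinate
$\langle e_S,\psi\rangle$ can be computed exactly in polynomial time.
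\end{slater}

\section{Discrete tomography}\label{sec:tomo}

\begin{defi}
For $x\in\R^d$ and a configuration $S$, let $x(S)=\sum_{i\in S}x_i$.
A family of configurations is \emph{additive} if it has the form
\[
\A(x,c)=\{S\mid x(S)<c\}
\]
for some $x\in\R^d$ and $c\in\R$.
\end{defi}

For three blocks with one particle each, the configurations are the cells of a box.
The additive families are then the additive sets of~\cite{flrs}, which after
sorting are the graphs of the additive matrices studied in~\cite{val}.
For one block they are the threshold hypergraphs; see~\cite{klre}.
If $X=\diag(x)$, then $\wh Xe_S=x(S)e_S$.

Additive matrices are plane partitions.
The analogous monotonicity lets us explore an additive family without seeing the
other configurations.

\begin{lemma}\label{le:list}
Given rational $x$ and $c$ and a positive integer $m$, one can list
$\min\{m,|\A(x,c)|\}$ members of $\A(x,c)$ in time polynomial in $m$ and the input length.
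\end{lemma}
\begin{proof}
A configuration $S_0$ that minimizes $x(S)$ is found by sorting each block.
If $S\ne S_0$, there are $i\in S_0\setminus S$ and $j\in S\setminus S_0$ in a common block,
and $x_i\le x_j$ by the minimality of $S_0$.
Replacing $j$ by $i$ brings $S$ closer to $S_0$ and does not increase $x(S)$.
So $\A(x,c)$ is either empty, or contains $S_0$ and is connected under adjacency.
Each configuration has at most $d^2$ neighbors, and breadth-first search from $S_0$
does the rest.
\end{proof}

\begin{defi}
A family $\A$ is \emph{removable} if there is a $\varphi\in V$ with
\[
\Pi_\A\varphi=0\qquad\text{and}\qquad \Pi_\A(\bo\varphi)=V_\A .
\]
We call $\varphi$ a \emph{witness} for $\A$.
\end{defi}

\begin{rema}\label{re:small}
A subfamily of a removable family is removable.
A removable family has at most $\dim\bo\le d^2$ members.
The space $\Pi_\A(\bo\varphi)$ depends only on the coordinates of $\varphi$ at the members
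of $\A$ and at their neighbors.
\end{rema}

The next proposition is a form of a known criterion; compare~\cite{besj,fra,res,vewa}.
We include the short proof.

\begin{prop}\label{pr:valid}
If $\A(x,c)$ is removable, then $x\cdot\lambda\ge c$ for all $\lambda\in\Delta$.
\end{prop}
\begin{proof}
Let $W$ be the span of the $e_S$ with $x(S)\ge c$, and let $\varphi\in W$ be a witness.
The differential at $(1,\varphi)$ of the map $B\times W\to V$, $(b,w)\mapsto bw$, has image
$\bo\varphi+W=V$.
So $BW$ contains a nonempty Zariski open set, and it is dense in $V$.

Let $\lambda\in\Delta$, $\Lambda=\diag(\lambda)$ and $X=\diag(x)$.
For $a\in\R$ let $U_a$ be the span of the $e_i$ with $x_i\ge a$.
Take a nonzero $\chi=bw\in BW$.
Apply the Gram--Schmidt process to the columns of $b$, in order of decreasing $x_i$.
This gives $b=uq$, where $u\in K$ and $q\in G$ preserves every $U_a$.
Then $q$ preserves $W$, so $u^{-1}\chi\in W$ and
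\begin{equation}\label{eq:energy}
\tr\bigl(uXu^*\rho(\chi)\bigr)=\tr\bigl(X\rho(u^{-1}\chi)\bigr)\ge c .
\end{equation}

We claim that $\tr(uXu^*\Lambda)\le x\cdot\lambda$.
The matrix $X$ is a scalar matrix plus a nonnegative combination of the orthogonal
projections onto the $U_a$.
So it suffices to show that the compression of $\Lambda$ to $uU_a=bU_a$ has trace at
most $\sum_{x_i\ge a}\lambda_i$.
This can be checked in each block.
Let $i_1<\dots<i_m$ be the indices in the block with $x_i\ge a$.
Since $b$ is lower triangular, $be_{i_l},\dots,be_{i_m}$ lie in the span of the $e_j$
in the block with $j\ge i_l$, and on this span $\Lambda\le\lambda_{i_l}$.
By the min-max principle, the $l$-th largest eigenvalue of the compression is at most
$\lambda_{i_l}$.
This proves the claim.

Together with~\eqref{eq:energy} it gives $c\le x\cdot\lambda+\|x\|\,\|\rho(\chi)-\Lambda\|$.
Since $BW$ is dense and $\Lambda\in M$, the last term can be made arbitrarily small.
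\end{proof}

\begin{exams}
For three fermions, the weights $x=-(1,1,0,1,0,\dots,0)$ and $c=-2$ give the family
with the single member $\{1,2,4\}$.
The vector $e_{\{1,2,3\}}$ is a witness, because $E_{43}\in\bo$.
This proves~\eqref{eq:bd}.

For $k$ qubits take $I_s=\{2s-1,2s\}$ and $N_s=1$.
Let $x_2=-1$, let $x_{2s}=1$ for $s\ge2$, and let all other weights and $c$ be zero.
The family has the single member $\{2,3,5,\dots,2k-1\}$, and $e_{\{1,3,5,\dots,2k-1\}}$ is a
witness.
We recover the polygon inequality $\lambda_2\le\lambda_4+\dots+\lambda_{2k}$ of~\cite{hss}.
\end{exams}

\begin{exam}
Consider an $a\times b$ integer matrix that is additive in the sense of~\cite{val}.
This means that there are weights $y_i$, $z_j$ such that a larger entry always has a
larger value of $y_i+z_j$.
List the cells as $(i_l,j_l)$ so that $w_l=y_{i_l}+z_{j_l}$ is weakly decreasing.
Take $V=\C^a\otimes\C^b\otimes\C^{ab}$, $x=(-y,-z,w)$ and $c=0$.
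A configuration $(i_l,j_l,l')$ lies in $\A(x,c)$ only if $l'>l$.
Hence $\sum_l e_{i_l}\otimes e_{j_l}\otimes e_l$ is a witness, and
$y\cdot\alpha+z\cdot\beta\le w\cdot\gamma$ for all $(\alpha,\beta,\gamma)\in\Delta$.
The row sums, the column sums and the sorted entries of the matrix satisfy this
inequality with equality.
These are the faces on which Vallejo's stable triples lie; see~\cite{kly,man}.
\end{exam}

\section{Geometry of additive families}\label{sec:geom}

In the next two lemmas $0<\delta\le1$, and $p\in[0,2]^d$ satisfies
\begin{equation}\label{eq:gap}
p_i-p_j\ge\delta\quad\text{whenever $i<j$ lie in the same block.}
\end{equation}
The first lemma says that a nearly critical point of $F$ is concentrated near one
level of an additive weight.

\begin{lemma}\label{le:first}
Let $\psi$ be a unit vector, with $H$ and $\xi$ as in~\eqref{eq:Hxi}.
Let $x$ be the diagonal of $H$, let $X=\diag(x)$, and let $c_0=\langle\psi,\wh X\psi\rangle$.
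Then
\[
\|H-X\|\le \frac{2d}{\delta}\|\xi\|,\qquad
\|(\wh X-c_0)\psi\|\le\frac{3d^2}{\delta}\|\xi\|,\qquad
c_0-x\cdot p=\|x\|^2 .
\]
\end{lemma}
\begin{proof}
Write $\rho=\rho(\psi)$.
By~\eqref{eq:R},
\[
[H,\rho]_{ij}=\tr([E_{ji},H]\rho)
=\langle\psi,\wh E_{ji}\xi\rangle-\langle\xi,\wh E_{ji}\psi\rangle ,
\]
which has absolute value at most $2\|\xi\|$.
On the other hand $[H,\rho]_{ij}=-[P,\rho]_{ij}=(p_j-p_i)\rho_{ij}$.
So every off-diagonal entry of $H$ has absolute value at most $2\|\xi\|/\delta$, which
gives the first inequality.
The number $c_0$ minimizes $\|(\wh X-c)\psi\|$ over $c\in\R$.
Therefore $\|(\wh X-c_0)\psi\|\le\|\xi\|+d\|H-X\|$, which gives the second.
Finally, $c_0-x\cdot p=\tr(XH)=\|x\|^2$.
\end{proof}

For $\varphi,v\in V$ let $D(\varphi,v)=R(\varphi,v)+R(v,\varphi)$.
Define a skew-Hermitian matrix $Z(\varphi,v)\in\g$ with zero diagonal by
\[
Z(\varphi,v)_{ij}=\frac{D(\varphi,v)_{ij}}{p_j-p_i}
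\qquad\text{for $i\ne j$ in the same block.}
\]
It is real linear in $\varphi$, and $\|Z(\varphi,v)\|\le 2d\|\varphi\|\|v\|/\delta$.
The second lemma turns the failure of a witness into a direction of descent.

\begin{lemma}\label{le:second}
Let $\A=\A(x,c)$ and $X=\diag(x)$.
Let $\varphi$ be a unit vector with $\Pi_\A\varphi=0$, let $v\in V_\A$ be a unit vector
orthogonal to $\bo\varphi$, and let $Z=Z(\varphi,v)$.
Then there is a Hermitian matrix $Q$ with
\[
\|Q\|=O(d^2/\delta),\qquad
\tr(XQ)\le\langle v,\wh Xv\rangle-\langle\varphi,\wh X\varphi\rangle ,
\]
such that, for $0\le t\le1$,
\[
F\bigl(e^{-tZ}(\varphi+tv)\bigr)=\bigl\|\rho(\varphi)-P+t^2Q+O(t^3d^3/\delta^2)\bigr\|^2 .
\]
\end{lemma}
\begin{proof}
Let $D=D(\varphi,v)$, and let $i\le j$ lie in the same block.
We have
\[
D_{ij}=\langle v,\wh E_{ji}\varphi\rangle+\overline{\langle v,\wh E_{ij}\varphi\rangle}.
\]
The first term is zero, because $E_{ji}\in\bo$.
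If $x_i\ge x_j$, then moving a particle from $j$ to $i$ does not lower $x(S)$.
In that case $\Pi_\A\wh E_{ij}\varphi=0$, and the second term is zero as well.
Therefore
\begin{equation}\label{eq:sign}
i\le j\ \text{ and }\ D_{ij}\ne0\quad\Longrightarrow\quad x_i<x_j .
\end{equation}
In particular $D$ has zero diagonal, and so $[Z,P]=D$.

Since $v\perp\varphi$, we have
\begin{align*}
\rho(\varphi+tv)&=\frac{\rho(\varphi)+tD+t^2\rho(v)}{1+t^2}
=\rho(\varphi)+tD+t^2\bigl(\rho(v)-\rho(\varphi)\bigr)+O(t^3d),\\
e^{tZ}Pe^{-tZ}&=P+tD+\tfrac12t^2[Z,D]+O(t^3d^3/\delta^2).
\end{align*}
The last error term comes from the third derivative, which is a unitary conjugate of
$[Z,[Z,D]]$.
The value $F(e^{-tZ}(\varphi+tv))$ is the squared norm of the difference of the two
left sides.
This gives the stated expansion, with
\[
Q=\rho(v)-\rho(\varphi)-\tfrac12[Z,D].
\]
The bound on $\|Q\|$ is clear.
Finally,
\[
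\tr(X[Z,D])=\tr([X,Z]D)=2\sum_{i<j}\frac{x_i-x_j}{p_j-p_i}\,|D_{ij}|^2 ,
\]
where the sum runs over pairs in a common block.
By~\eqref{eq:gap} and~\eqref{eq:sign} every term is nonnegative.
This gives the bound on $\tr(XQ)$.
\end{proof}

\begin{theo}\label{th:ineq}
Let $p\in[0,1]^d$ be dominant.
Then $p\notin\Delta$ if and only if there are integers $x_1,\dots,x_d,c$, with
$|x_i|\le d!$ and $|c|\le d\cdot d!$, such that $\A(x,c)$ is removable and $x\cdot p<c$.
\end{theo}
\begin{proof}
One direction is Proposition~\ref{pr:valid}.
For the other, let $p\notin\Delta$.
Put $p'_i=p_i+\delta(d-i)$, where $\delta>0$ is so small that $p'\in[0,2]^d$ and
$\|p'-p\|<\dist(p',\Delta)$.
Then $p'$ satisfies~\eqref{eq:gap}.
Let $\psi$ be a unit vector that minimizes the function $F$ attached to $p'$.
Lemma~\ref{le:taylor} shows that $\xi=0$.
By Lemma~\ref{le:first}, $H=X$ is diagonal and $\wh X\psi=c_0\psi$.
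Hence $\Pi_\A\psi=0$ for $\A=\A(x,c_0)$.

Suppose that $\psi$ is not a witness for $\A$.
Then some unit vector $v\in V_\A$ is orthogonal to $\bo\psi$.
Apply Lemma~\ref{le:second} with $\varphi=\psi$.
We get $\tr(XQ)<0$, and $F$ takes the value $F(\psi)+2t^2\tr(XQ)+o(t^2)$ as $t\to0$.
This contradicts minimality, so $\A$ is removable.
By~\eqref{eq:hw} we have $\|x\|=\dist(p',\Delta)>\|p-p'\|$.
Therefore
\[
x\cdot p\le x\cdot p'+\|x\|\|p-p'\|<x\cdot p'+\|x\|^2=c_0 .
\]

It follows that $p$ lies outside the convex hull of the indicator vectors of the
configurations $S\notin\A$.
This nonempty polytope has vertices in $\{0,1\}^d$.
So it is an intersection of half-spaces whose boundaries are affinely spanned by points
of $\{0,1\}^d$.
(If it is not full-dimensional, first extend an affine basis of it by such points.)
By Cramer's rule these half-spaces have the form $\{y\mid x'\cdot y\ge c'\}$, with
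integers $|x'_i|\le d!$ and $|c'|\le d\cdot d!$.
Choose one that does not contain $p$.
Then $\A(x',c')\subseteq\A$, so $\A(x',c')$ is removable.
\end{proof}

We obtain the well-known convexity of $\Delta$, together with a separation bound that
does not involve $\dim V$.

\begin{coro}\label{co:gap}
The set $\Delta$ is a convex polytope.
If $p\in[0,1]^d$ is dominant, $p\notin\Delta$, and $mp$ is integral for a positive
integer $m$, then $\dist(p,\Delta)\ge 1/(m\,d\cdot d!)$.
\end{coro}
\begin{proof}
Theorem~\ref{th:ineq} describes $\Delta$ by finitely many linear inequalities.
If $p$ violates one of them, it does so by at least $1/m$, and $\|x\|\le d\cdot d!$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

It suffices to reach the accuracy $4\eps$ in place of $\eps$.
We may also assume that $\eps$ is a power of $\frac12$, that $\eps\le1/d$, and that $\eps$
is smaller than a suitable absolute constant.
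Put $\delta=\eps^3$ and $p'_i=p_i+\delta(d-i)$.
Then $p'\in[0,2]^d$ satisfies~\eqref{eq:gap}, and $\|p'-p\|\le\eps$.
In this section $P$, $F$, $H$ and $Z$ refer to $p'$.
We have made no attempt to reduce the exponents below.

\begin{algo}
Start with $\psi=e_S$ for any configuration $S$, and repeat the following round.
In its description $\psi$ is scaled to be a unit vector; the stored vector is not
normalized.

(1) Compute $H$, its diagonal $x$, and $c_0=\langle\psi,\wh X\psi\rangle$, where $X=\diag(x)$.
Let $\A=\A(x,c_0-\eps^2)$.
List a subfamily $\A'\subseteq\A$ with $\min\{|\A|,d^2+1\}$ members.

(2) The \emph{first candidate} is $g\psi$, where $g=I-\eps^{85}H$.

(3) Let $\varphi_0=\psi-\Pi_\A\psi$.
If there is a unit vector $v\in V_{\A'}$ orthogonal to $\bo\varphi_0$, choose one.
The \emph{second candidate} is then $g(\psi+tv)$, where $t=\eps^{13}$ and
$g=e^{-tZ(\psi,v)}$.

(4) Each candidate has the form $g(\psi+w)$, with $g\in G$ and $w\in V_{\A'}$.
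Round $g$ within $\g$, and $w$ within $V_{\A'}$, with errors of norm at most $\eps^{170}$.
If a rounded candidate lowers $F$ by at least $\eps^{163}$, make it the new $\psi$.
Otherwise stop and return $\psi$.
\end{algo}

In both candidates $\|g-I\|=O(\eps^9)$ and $\|w\|\le\eps^{13}$.
For matrices $g$, $g'$ this close to $I$, the operators that they induce on $V$ differ
by $O(d\|g-g'\|)$ in operator norm.
So, by Lemma~\ref{le:taylor}, rounding changes the value of $F$ by $O(\eps^{167})$.

\begin{prop}\label{pr:time}
The algorithm runs in time polynomial in $1/\eps$ and the bit length of $p$.
\end{prop}
\begin{proof}
Since $0\le F\le 9d$, there are $O(\eps^{-164})$ rounds.
Each round adds at most $d^2+1$ basis vectors to the current sum of Slater determinants,
and then applies one element of $G$ to all terms.
So the number of terms stays polynomial.

For a fixed $b=O(\log(1/\eps))$, we round the real and imaginary parts of the entries
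of $g$ to multiples of $2^{-b}$.
If the stored vector has norm in $[2^a,2^{a+1})$, we round the coordinates of the added
vector in the same way to multiples of $2^{a-b}$.
The norm changes by a factor between $\frac12$ and $2$ in each round.
Hence, after $r$ rounds, all stored matrices and coefficients have entries with
$O(r\log(1/\eps))$ bits.

By Paragraph~\ref{pa:slater}, the quantities $H$, $x$, $c_0$ and the values of $F$ are
computed exactly.
The family $\A'$ is found by Lemma~\ref{le:list}.
By Remark~\ref{re:small}, step (3) needs the coordinates of $\varphi_0$ only at the members
of $\A'$ and their neighbors.
Each of these is zero or a coordinate of $\psi$, according to the value of $x(S)$.
So exact linear algebra decides whether $v$ exists, and finds a multiple of it.
What remains is to approximate square roots and the exponential of a small matrix,
which takes polynomial time.
\end{proof}

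\begin{lemma}\label{le:cand1}
If $\|\xi\|>\eps^{39}$, the algorithm does not stop in the current round.
\end{lemma}
\begin{proof}
Let $s=\eps^{85}$.
We have $d\|H\|=O(\eps^{-2})$.
Expanding the action of $I-sH$ on a wedge product gives
\[
(I-sH)\psi=\psi-s\wh H\psi+O(s^2\eps^{-4}).
\]
Moreover $\langle\xi,\wh H\psi\rangle=\|\xi\|^2$ and $\|\xi\|=O(\eps^{-2})$.
By Lemma~\ref{le:taylor}, the value of $F$ at the first candidate is
\[
F(\psi)-4s\|\xi\|^2+O(s^2\eps^{-6})\le F(\psi)-4\eps^{163}+O(\eps^{164}).
\]
After rounding, the decrease is still at least $\eps^{163}$.
\end{proof}

\begin{lemma}\label{le:cand2}
If $\|\xi\|\le\eps^{39}$ and the second candidate exists, the algorithm does not stop in
the current round.
\end{lemma}
\begin{proof}
Lemma~\ref{le:first} gives
\begin{equation}\label{eq:near}
\|H-X\|\le2\eps^{35},\qquad \|(\wh X-c_0)\psi\|\le3\eps^{34}.
\end{equation}
Every $S\in\A$ has $|x(S)-c_0|>\eps^2$, so $\|\Pi_\A\psi\|\le3\eps^{32}$.
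Let $\varphi=\varphi_0/\|\varphi_0\|$.
Then $\|\varphi-\psi\|=O(\eps^{32})$, and Lemma~\ref{le:taylor} gives
\begin{equation}\label{eq:phi}
\|\rho(\varphi)-\rho(\psi)\|=O(\eps^{31}),\qquad F(\varphi)=F(\psi)+O(\eps^{30}).
\end{equation}

The vectors $\varphi$ and $v$ satisfy the hypotheses of Lemma~\ref{le:second}, with
$c=c_0-\eps^2$.
Let $Z=Z(\varphi,v)$ and let $Q$ be the matrix given by that lemma, so that
$\|Q\|=O(\eps^{-5})$.
We have $\langle v,\wh Xv\rangle<c_0-\eps^2$.
By~\eqref{eq:phi} and $\|x\|=O(\eps^{-1})$, we also have
$\langle\varphi,\wh X\varphi\rangle=c_0+O(\eps^{30})$.
Hence $\tr(XQ)\le-\eps^2+O(\eps^{30})$.
By~\eqref{eq:near} and~\eqref{eq:phi}, $\|\rho(\varphi)-P-X\|=O(\eps^{31})$.
Therefore
\[
\tr\bigl((\rho(\varphi)-P)Q\bigr)\le-\eps^2+O(\eps^{26}).
\]
For $t=\eps^{13}$, the error term in Lemma~\ref{le:second} has norm $O(\eps^{30})$.
Also $\|t^2Q\|=O(\eps^{21})$ and $\|\rho(\varphi)-P\|=O(\eps^{-1})$.
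Expanding the square, we obtain
\[
F\bigl(e^{-tZ}(\varphi+tv)\bigr)\le F(\varphi)-2\eps^{28}+O(\eps^{29}).
\]

Finally, $\|Z(\psi,v)-Z\|=O(\eps^{28})$.
So the unitary operators induced on $V$ by $e^{-tZ(\psi,v)}$ and $e^{-tZ}$ differ by
$O(td\eps^{28})=O(\eps^{40})$.
Thus the second candidate is within $O(\eps^{32})$ of $e^{-tZ}(\varphi+tv)$, a vector of
norm $\sqrt{1+t^2}$.
The values of $F$ at these two vectors differ by $O(\eps^{30})$.
With~\eqref{eq:phi}, this shows that the second candidate lowers $F$ by at least
$\eps^{28}$, which is more than enough after rounding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The running time is given by Proposition~\ref{pr:time}.
Consider the round in which the algorithm stops.
By Lemmas~\ref{le:cand1} and~\ref{le:cand2}, we have $\|\xi\|\le\eps^{39}$, and no nonzero
vector of $V_{\A'}$ is orthogonal to $\bo\varphi_0$.
This means that $\Pi_{\A'}(\bo\varphi_0)=V_{\A'}$.
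Hence $|\A'|\le d^2$, and by the choice of $\A'$ this forces $\A'=\A$.
So $\varphi_0$ is a witness for $\A$.

By Proposition~\ref{pr:valid} and Lemma~\ref{le:first}, every $\lambda\in\Delta$ satisfies
\[
x\cdot(\lambda-p')\ge c_0-\eps^2-x\cdot p'=\|x\|^2-\eps^2 .
\]
Therefore $\|x\|^2\le\|x\|\dist(p',\Delta)+\eps^2$, which implies
$\|x\|\le\dist(p',\Delta)+\eps$.
Lemma~\ref{le:first} also gives $\|H\|\le\|x\|+2\eps^{35}$.
Since $\|p-p'\|\le\eps$, we conclude that
\[
\|\rho(\psi)-\diag(p)\|\le\|H\|+\eps\le\dist(p,\Delta)+4\eps .\qedhere
\]
\end{proof}

\begin{rema}
The last round also yields the inequality $x\cdot\lambda\ge c_0-\eps^2$, valid on $\Delta$,
together with a witness.
So the algorithm certifies that the state it returns is nearly optimal.
\end{rema}

\section{Exact membership}\label{sec:exact}

Theorem~\ref{th:ineq} provides short proofs that $p\notin\Delta$.
In the opposite direction, a state with spectrum $p$ is too long to write down.
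We replace it by a recursive decomposition of its density matrix along level sets of
additive weights.

A format is \emph{large} if $\dim V>d^2$, and \emph{small} otherwise.
Its \emph{center} is the matrix $\sigma$ that equals $N_s/|I_s|$ times the identity on
the $s$-th block.

\begin{lemma}\label{le:center}
If the format is large, then $t\sigma+(1-t)\rho\in M$ for all $\rho\in M$ and $0\le t\le1$.
\end{lemma}
\begin{proof}
The group $G'=\prod_s{\rm SL}(\C^{I_s})$ has dimension less than $\dim V$, so it has no
dense orbit in $V$.
By Rosenlicht's theorem there is a nonconstant rational invariant.
As $G'$ is connected and has no nontrivial characters, every rational invariant is a
quotient of invariant polynomials (see~\cite[\S\S2--3]{povi} for both facts).
So there is an invariant homogeneous polynomial of positive degree, and the closure
of some orbit does not contain $0$.

Following Kempf and Ness~\cite{kene}, take a vector $\psi$ of least norm in that closure.
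Let $Y\in\g$ be Hermitian and traceless on each block.
Differentiating $\|e^{tY}\psi\|^2$ at $t=0$ gives $\tr(Y\rho(\psi))=0$.
Hence $\rho(\psi)=\sigma$, and $\sigma\in M$.

Since $\sigma$ is scalar on each block, the spectrum of $t\sigma+(1-t)\rho$ is the
corresponding convex combination of the spectra of $\sigma$ and $\rho$.
It lies in $\Delta$ by Corollary~\ref{co:gap}.
\end{proof}

Let $J_1,\dots,J_l$ be a partition of $[d]$ that strictly refines $I_1,\dots,I_k$.
A \emph{sector} is a format with these blocks and with particle numbers $n_1,\dots,n_l$
that add up to $N_s$ inside each $I_s$.
The space $V$ is the orthogonal sum of the state spaces of the sectors.
A set of sectors for one partition is \emph{separated} if no member arises from another
by moving a single particle to a different block.
The operators $\wh E_{ij}$ have no matrix entries between distinct members of a
separated set.
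So, for unit vectors $\psi_a$ in these sectors and weights $w_a\ge0$ with sum $1$,
\begin{equation}\label{eq:sep}
\rho\Bigl(\sum_a\sqrt{w_a}\,\psi_a\Bigr)=\sum_aw_a\,\rho(\psi_a).
\end{equation}

\begin{lemma}\label{le:ray}
Let $\rho\in M$ and $\rho\ne\sigma$.
Then there are $0\le t<1$, $u\in K$, a separated set of sectors, unit vectors $\psi_a$ in
them, and weights $w_a\ge0$ with sum $1$, such that
\[
\rho=t\sigma+(1-t)\,u\Bigl(\sum_aw_a\,\rho(\psi_a)\Bigr)u^* .
\]
\end{lemma}
\begin{proof}
Since $M$ is compact, there is a largest $r\ge1$ with $\sigma+r(\rho-\sigma)\in M$.
Write this matrix as $\rho(\psi)$ for a unit vector $\psi$, and put $t=1-1/r$.
Then $\rho=t\sigma+(1-t)\rho(\psi)$.

Regard the density matrix as a map to the affine space of Hermitian matrices in $\g$
with block traces $N_s$.
By the maximality of $r$, this map is not a submersion at $\psi$.
So there is a nonzero Hermitian $Y\in\g$, traceless on each block, that is orthogonal
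to the image of the differential.
By~\eqref{eq:diff}, $\psi$ is an eigenvector of $\wh Y$.

Write $Y=u\diag(y)u^*$ with $u\in K$, and split each block according to the values of $y$.
This is a strict refinement.
The additive weight $y(S)$ is constant on each sector, and it has the same value on all
sectors in which $u^{-1}\psi$ has a nonzero component.
A particle moved between two sectors stays inside some $I_s$, so such a move changes
$y(S)$.
Hence these sectors are separated, and~\eqref{eq:sep} applies to $u^{-1}\psi$.
\end{proof}

\begin{trees}
A \emph{decomposition tree} is a finite rooted tree whose nodes are formats on $[d]$,
subject to two rules.

(a) A small node is a leaf, and it carries a nonzero vector of its state space.

(b) A large node carries an element of its group $K$.
Its children, if it has any, form a separated set of its sectors.

For a node $\nu$, let $\tau_\nu$ be the density matrix of its vector if $\nu$ is small,
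and its center if $\nu$ is large.
Let $u_\nu$ be the product of the unitary matrices at the proper ancestors of $\nu$,
starting with the root on the left.
The matrices $u_\nu\tau_\nu u_\nu^*$ are the \emph{atoms} of the tree.
The number of blocks increases along each path from the root, so such a path has at
most $d$ nodes.
\end{trees}

\begin{prop}\label{pr:tree}
Fix the format at the root.
Every convex combination of the atoms of a decomposition tree lies in $M$.
Conversely, every element of $M$ is a convex combination of the atoms of a
decomposition tree with at most $d(d^2+1)$ nodes.
\end{prop}
\begin{proof}
We prove the first claim by induction on the height.
It is clear for a small root, and Lemma~\ref{le:center} covers a large root without
children.
Otherwise a convex combination of the atoms has the form
$t\sigma+(1-t)u(\sum_aw_a\rho_a)u^*$, where $\rho_a$ is a convex combination of the atoms
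of the subtree at the child $a$.
By induction, $\rho_a$ is the density matrix of a vector in the sector $a$.
Now use~\eqref{eq:sep}, the $K$-invariance of $M$, and Lemma~\ref{le:center}.

For the converse, apply Lemma~\ref{le:ray} repeatedly.
Stop at small formats, and whenever the current matrix is the center.
This writes the given element as a convex combination of the atoms of a finite tree.
The atoms lie in a real vector space of dimension $d^2$.
By Carath\'eodory's theorem, $d^2+1$ of them suffice.
Keep only these nodes and their ancestors.
A subset of a separated set is separated, so the result is a decomposition tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exact}]
We may assume that $p$ is dominant and lies in $[0,1]^d$, as otherwise $p\notin\Delta$.

A certificate for $p\notin\Delta$ consists of integers $x$, $c$ as in
Theorem~\ref{th:ineq} and a witness $\varphi$ for $\A=\A(x,c)$.
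We show that $\varphi$ can be chosen short.
The condition $\Pi_\A(\bo\varphi)=V_\A$ says that some minor of order $|\A|\le d^2$ of the
map $\bo\to V_\A$ is nonzero.
By Remark~\ref{re:small}, this minor is a nonzero polynomial of degree at most $d^2$ in
the coordinates of $\varphi$ at the neighbors of $\A$ outside $\A$.
There are at most $d^4$ such neighbors.
So we may take these coordinates in $\{0,1,\dots,d^2\}$ and all others equal to zero.
The verifier runs Lemma~\ref{le:list} with $m=d^2+1$ and rejects if it finds that many
members.
Otherwise it knows $\A$, and it checks the witness and the inequality $x\cdot p<c$.
Soundness is Proposition~\ref{pr:valid}.
Thus the problem is in $\coNP$.

Now let $m$ be the least common denominator of $p$.
Put $\gamma=1/(m\,d\cdot d!)$ and $\zeta=\gamma/(Cd^3)$, where $C$ is a large absolute
constant.
Note that $\log(1/\zeta)$ is polynomial in the input length.
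A certificate for $p\in\Delta$ consists of a decomposition tree with at most $d(d^2+1)$
nodes and with data over $\Q(\sqrt{-1})$, together with rational convex weights on its
atoms.
We relax one rule: the matrix $u$ at a large node must be block diagonal for that
node, but it need only satisfy $\|u^*u-I\|\le\zeta$.
The verifier checks the rules, computes the weighted sum of the atoms, and accepts if
this sum is within $\gamma/2$ of $\diag(p)$.
This takes polynomial time, because the vector at a small node has at most $d^2$
coordinates.

Suppose that the verifier accepts.
Replace each $u$ by the unitary factor of its polar decomposition, which is block
diagonal and lies within $\zeta$ of $u$.
Each atom changes by $O(d^2\zeta)$.
By Proposition~\ref{pr:tree}, some element of $M$ is at distance less than $\gamma$ from
$\diag(p)$.
Then $\dist(p,\Delta)<\gamma$ by~\eqref{eq:hw}, and Corollary~\ref{co:gap} gives $p\in\Delta$.

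Conversely, let $p\in\Delta$.
Apply Proposition~\ref{pr:tree} to $\diag(p)\in M$, with unit vectors at the small nodes.
Round the unitary matrices, the vectors and the weights to accuracy $\zeta/(Cd^4)$,
keeping the block structure and keeping the weights convex.
The result has polynomial length and is accepted.
Thus the problem is in $\NP$.
\end{proof}

\section{Relations with previously known results}\label{sec:rel}

We first derive the corollaries of the introduction.

For Corollary~\ref{co:fermi}, the distance from $\Gamma$ to $M$ equals the distance from
the spectrum of $\Gamma$ to $\Delta$.
Approximate this spectrum within $\eps/8$ by a dominant rational $p\in[0,1]^d$, and apply
Theorem~\ref{th:main} with accuracy $\eps/8$.
The two cases are told apart by testing whether $\|\rho(\psi)-\diag(p)\|\le 3\eps/2$.

Corollary~\ref{co:qmp} for pure states is the case $N_1=\dots=N_k=1$ of the two theorems.
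For a mixed state with $r$ prescribed nonzero eigenvalues, add a block of $r$ orbitalsholding one particle.
By purification, the spectrum of the new block is that of the mixed state.
In the approximate version the error is allowed on these eigenvalues too.

For Corollary~\ref{co:kron} we use Mumford's theorem~\cite[Appendix]{ness}; see
also~\cite{bri}.
It states that, for a dominant integral vector $\mu$, one has $\mu/n\in\Delta$ if and only
if, for some $m\ge1$, the irreducible $G$-module with highest weight $m\mu$ occurs in
${\rm Sym}^{mn}V$.
For (a), take one particle in each block, with $|I_s|$ equal to the length of $\mu^s$.
For (b), take a single block whose size is the length of $\mu$; the answer is negative
if this length is less than $N$.
In contrast, the positivity of a single Kronecker or plethysm coefficient is
$\NP$-hard~\cite{imw,fiik}, and the proofs of that fact also use discrete tomography.

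Several ingredients of our proofs are adapted from earlier work.
Descriptions of $\Delta$ close to Theorem~\ref{th:ineq} are due to Berenstein and
Sjamaar~\cite{besj}, Franz~\cite{fra}, Ressayre~\cite{res}, and Vergne and
Walter~\cite{vewa}.
The bound of Remark~\ref{re:small} is implicit in the dimension conditions
of~\cite{res,vewa}.
Our $\coNP$ certificate is essentially that of~\cite{bcmw}; what we add is that it can
be written and checked without listing the configurations.
The $\NP$ certificate of~\cite{bcmw} is an approximate state, of length $\dim V$, combined
with a separation bound like Corollary~\ref{co:gap}.
Proposition~\ref{pr:tree} takes the place of that state.

That the squared norm of a moment map has no spurious local minima goes back to
Kirwan~\cite{kir}, and escaping from saddle points by a second-order step is a standard
device in optimization~\cite{ghjy}.
Lemmas~\ref{le:first} and~\ref{le:second} are a quantitative form of Kirwan's observation,
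in which the escape direction is supported on a small part of an additive family.
Our first candidate is the gradient step used in scaling algorithms~\cite{bfg2}.
Those algorithms stay in a single orbit, so to reach all of $\Delta$ they start from a
random vector of $V$.
The second candidate leaves the orbit, and this removes both the randomness and the
need to store a general vector.

Recent work on computing moment polytopes of tensors and on optimizing over
them~\cite{vdb,dsw} treats, to our knowledge, tensors given by all their entries.
Reuvers~\cite{reu} showed that for large systems $\Delta$ fills most of the volume of the
polytope defined by~\eqref{eq:pauli}.
That result does not decide the remaining points, which include spectra close to that of
a single Slater determinant.
Theorems~\ref{th:main} and~\ref{th:exact} apply to all of them.

\end{document}
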